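# Local connectivity of the Julia set of real rational maps

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and statement of the theorems

A basic problem in complex dynamics is to decide which connected Julia sets are locally connected. For maps with real coefficients the positive answers have come from complex bounds, and most of them concern polynomials. Call a rational map *real* if it preserves $\hat{\mathbb R}=\mathbb R\cup\{\infty\}$, and call a point $c$ *recurrent* if $c\in\omega(c)$. We shall prove the following.

**Main Theorem.** *Let $f$ be a real rational map of degree at least two, and assume that every recurrent critical point in its Julia set belongs to $\hat{\mathbb R}$. If the Julia set is connected, then it is locally connected.*

Nothing is assumed about the other critical points, the periodic points or the combinatorics. Any invariant circle can play the role of $\hat{\mathbb R}$.

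Levin and van Strien [LS1] proved this for $z^\ell+c$ with $c$ real; for $\ell=2$ see also [GS] and [LY]. It was extended to real polynomials with real critical points of even order in [KSS]. The strongest result of this kind known to us is due to Clark, van Strien and Trejo [CST], and covers real polynomials all of whose critical points are real. Finitely renormalizable complex polynomials with only hyperbolic periodic points are treated in [KS].

In a different direction, local connectivity is known for geometrically finite maps [TY] and for semi-hyperbolic maps [CJY], [Mih]. It is also known for certain Blaschke products with one critical point on the circle [Pe], [Yam], [LS2]. For circle homeomorphisms with several critical points, the results we know of require a rotation number of bounded type [ESY], [Yang].

The Main Theorem contains the local connectivity theorem of [CST]. It applies moreover to all real rational maps with real critical points, and to infinitely renormalizable real polynomials with non-real, non-recurrent critical points. It also allows multicritical circle homeomorphisms of arbitrary irrational rotation number.

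The assumption on the critical points cannot be dropped, even for cubic polynomials. The map $z+(z^2+1)(uz+v)$ fixes $i$ with multiplier $1-2u+2iv$, so for suitable real $u,v$ the point $i$ is a Cremer point. A critical orbit accumulates at $i$. Hence the two critical points are complex conjugate and have bounded orbits. The Julia set is therefore connected, but it is not locally connected [Mil, §18].

Our second result does not need connectedness. The property in it is called backward stability in [Le1]; for polynomials compare [BO].

**Theorem A.** *Let $f$ be a real rational map of degree at least two whose recurrent critical points in the Julia set are real. Let $y$ be a point of the Julia set which is not a parabolic periodic point. Then for each $\epsilon>0$ there is a disc $B$ around $y$ such that all components of $f^{-n}(B)$, $n\ge0$, have diameter less than $\epsilon$.*

For polynomials connectedness can be removed from the Main Theorem as well.

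**Corollary B.** *If the map in Theorem A is a polynomial, then every component of its Julia set is locally connected.*

We do not prove Corollary B for rational maps.

The proof uses no complex bounds, and its only deep input from interval dynamics consists of the absence of wandering intervals and the real bounds of [SV]. We pull back a non-real point $z$ together with a real point $x$, and follow the Poisson kernel $|\operatorname{Im}z|/|z-x|^2$. By Julia's lemma it is multiplied at least by the derivative along the real orbit, and each critical point on the way gives a definite extra gain. If the kernel became small all the same, a real interval would be contracted into itself, and $f$ would have an attracting cycle close to its Julia set.

Several ingredients are borrowed. The use of slit planes is Sullivan's [Su], and the alternative that a point either follows the real line or jumps away from it is from [LY]. Our invariant region resembles the domains of [LS1, §9]. Section 3 develops an argument of Mañé [Ma]. Limits of rescaled iterates are used for bounded combinatorics in [Le2].

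Section 2 contains background. Sections 3, 4 and 5 deal respectively with chains of bounded order, the Poisson kernel and real bounds. In Section 6 we combine these, and in Sections 7 and 8 we deduce the theorems.

## 2. Some notation and background

Let $f$ be as in Theorem A and let $J$ be its Julia set. Let $X\subset\hat{\mathbb R}$ be the union of the sets $\omega(c)$ over the recurrent critical points $c\in J$. It is compact and forward invariant.

By [Ma], the boundary of a Siegel disc or Herman ring would lie in $X$. Such a domain would contain a half-plane, so that $J\subset\hat{\mathbb R}$ and every Fatou component would be completely invariant under $f^2$. This is impossible, so the Fatou set consists of attracting and parabolic basins.

A recurrent critical point of an iterate of $f$ in $J$ lies in $X$. So we may pass to an iterate, and assume that all attracting and parabolic cycles are fixed points, the latter with multiplier $1$. Let $d$ be the degree of $f$, let $b$ be the number of its critical points, and let $\mathrm{Par}$ be the set of parabolic points.

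Distances are spherical. Near a real point we use as coordinate a real rotation of the sphere which moves it to $0$. *Symmetric* means invariant under complex conjugation. A small symmetric simply connected domain meets $\hat{\mathbb R}$ in an interval, its *trace*, which cuts it into two *halves*. We write $[Q,Q']$ for the smallest interval containing $Q$ and $Q'$, and $3T$ for the open interval concentric with $T$ and three times as long.

At a parabolic point write $f(z)=z+az^{k+1}+\cdots$ in a Möbius coordinate, and put $w=-1/(kaz^k)$. Let $A$ be the union of the petals $\{\operatorname{Re}w>L\}$, with $L$ large, and of small round discs about the attracting points. We choose $A$ symmetric. Then $f(\bar A)\subset A\cup\mathrm{Par}$, $\bar A\cap J=\mathrm{Par}$, and every orbit in the Fatou set enters $A$. Put
$$Y=\hat{\mathbb C}\setminus\bar A,\qquad G=Y\setminus\hat{\mathbb R}.$$
Both sets are backward invariant, and $\bigcap f^{-n}(Y)\subset J$. No critical point in $Y$ is periodic, and the recurrent ones lie in $X$.

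The local inverse of $f$ at a parabolic point is $w\mapsto w-1+o(1)$. Hence points of $Y$ which are sufficiently near that point stay in any prescribed neighbourhood of it under all iterates of the local inverse.

The sets $A$ and $G$ are semialgebraic. We shall use that a semialgebraic set is a finite union of path-connected sets of arbitrarily small diameter.

A *pullback* of a connected set $E$ is a component of $f^{-n}(E)$, $n\geq 0$. A *chain* is a sequence $B_0,B_1,\dots$ in which $B_{k+1}$ is a component of $f^{-1}(B_k)$. A *real chain* of intervals $T_0,T_1,\dots$ is defined in the same way for $f|\hat{\mathbb R}$. Its *order* is the number of $k\ge1$ for which $T_k$ contains a critical point.

Fix a small $\epsilon_0<\operatorname{diam}J$ such that:

- the critical points are more than $\epsilon_0$ apart;
- the non-real ones are more than $\epsilon_0$ away from $\hat{\mathbb R}$;
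- no non-recurrent one returns to its own $\epsilon_0$-neighbourhood.

Fix $\epsilon_1<\epsilon_0$ such that, for each simply connected domain of diameter less than $2\epsilon_1$, the components of its preimage are simply connected and have diameter less than $\epsilon_0$.

The next lemma is standard [CJY, §2]. It follows from the compactness of normalized Blaschke products of bounded degree and from Koebe's theorem.

**Lemma 2.1.** *Let $F:U\to V$ be a proper holomorphic map of degree at most $D$ between simply connected proper subdomains of $\mathbb C$. Let $E\subset U$ be connected, and let $F(E)$ have hyperbolic diameter at most $K$. Then $E$ has hyperbolic diameter at most $K'(K,D)$, where $K'\to0$ as $K\to0$. Moreover, $U$ contains the $\kappa\operatorname{diam}E$-neighbourhood of $E$, where $\kappa=\kappa(K,D)>0$.*

An analytic circle map has no wandering intervals. Also, an interval $T$ with $\inf|f^n(T)|=0$ is either wandering or attracted to a periodic orbit. See [MS, Chapter IV] and [SV] for these facts.

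**Lemma 2.2.** *For each $\epsilon>0$ there is $\delta>0$ with the following property. If $Z$ is a round disc or a real interval, $\operatorname{diam}Z\ge\epsilon$ and $f^n(Z)\subset Y$, then $\operatorname{diam}f^n(Z)\ge\delta$. If $Z$ is a disc and also $\operatorname{diam}f^n(Z)<\epsilon_0$, then $n$ is bounded in terms of $\epsilon$.*

*Proof.* Otherwise we find one disc or interval $Z$, and $n_j\to\infty$, such that $f^{n_j}(Z)\subset Y$. So $Z\subset J$. For a disc these images have diameter less than $\epsilon_0$, although they eventually cover $J$. For an interval their lengths tend to $0$, so $Z$ is attracted to a real periodic orbit. The multiplier of this orbit is real, so only countably many points of $J$ are attracted to it. ∎

## 3. Pullbacks along chains of bounded order

The first lemma is a uniform version of Mañé's theorem, with essentially his proof.

**Lemma 3.1.** *For all $K,\epsilon>0$ there is $\delta>0$ with the following property. Let $W\subset Y\setminus X$ be a simply connected domain of diameter less than $\delta$, and let $E\subset W$ be connected, of hyperbolic diameter at most $K$. Then every pullback of $E$ has diameter less than $\epsilon$.*

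*Proof.* It suffices to treat hyperbolic discs $B\subset W$ of radius $K$. A disc of radius $K+1$ is covered by $M=M(K)$ of these, and we may assume $Md^b\epsilon<\epsilon_1$. Suppose the assertion holds for pullbacks by $f^k$, $k<n$. Let $B_n$ be a pullback of $B$ by $f^n$. Let $B'_k$ be the chain which starts with the concentric disc $B'$ of radius $K+1$ and has $B'_n\supset B_n$.

We claim that each $B'_k$ is simply connected and has diameter less than $\epsilon_0$. Suppose this holds up to some $k<n$. The chain lies in $Y\setminus X$, so up to time $k$ it contains each critical point at most once. Hence $f^k|B'_k$ has degree at most $d^b$. The covering discs meet $B'$ in convex sets, so $B'_k$ is covered by $Md^b$ sets of diameter less than $\epsilon$. Thus $\operatorname{diam}B'_k<\epsilon_1$, which gives the claim for $k+1$.

In particular $f^n|B'_n$ has degree at most $d^b$. By Lemma 2.1, $B'_n$ contains a round disc of radius $\kappa\operatorname{diam}B_n$. Its image lies in $W$, so Lemma 2.2 gives $\operatorname{diam}B_n<\epsilon$ if $\delta$ is small. ∎

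**Lemma 3.2.** *Lemma 3.1 also holds when $W\subset Y$ is symmetric and simply connected, provided $E$ avoids $\hat{\mathbb R}$ and has hyperbolic distance at least $1/K$ from $X\cap W$.*

*Proof.* From each point of $X\cap W$ draw the geodesic ray perpendicular to the trace, into the half not containing $E$. Removing these rays leaves a simply connected domain $W'\subset Y\setminus X$. The connected set $E$ has distance at least $1/K$ from the rays, so its hyperbolic diameter in $W'$ is bounded in terms of $K$. ∎

**Proposition 3.3.** *For all $D$, $K\ge2$ and $\epsilon>0$ there is $\delta>0$ with the following property. Let $W\subset Y$ be a symmetric simply connected domain of diameter less than $\delta$, with trace $T_0$. Let $T_0,\dots,T_n$ be a real chain of order at most $D$. Let $B\subset W$ be a hyperbolic disc of radius $K$ centred on $T_0$, and let $B_n$ be a pullback by $f^n$ which meets $T_n$.*

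*Then $B_n$ is symmetric and simply connected, its trace lies in $T_n$, and $\operatorname{diam}B_n<\epsilon$. The map $f^n:B_n\to B$ has degree at most $d^D$ and only real critical values.*

*Proof.* By Lemma 2.2 the $T_k$ are shorter than $\epsilon_1$. Consider a chain of symmetric simply connected domains of diameter less than $\epsilon_0$, which starts inside $W$ and meets the $T_k$. Its traces lie in the $T_k$ and its critical points are real, so its degree is at most $d^D$.

Cover the concentric disc $B'$ of radius $K+1$ by $M=M(K)$ hyperbolic discs of two kinds. Those of the first kind have radius $1$ and are centred on $T_0$. Those of the second kind have radius $1/4$, and their centres are at distance at least $1/2$ from $T_0$. Put $\epsilon_2=\epsilon_1/(2Md^D)$. We may take $\epsilon<\epsilon_2$ as small as we please.

As in Lemma 3.1, we assume the assertion for chains shorter than $n$ and consider the chain $B'_k$. It suffices to show the following for $k<n$: if $B'_0,\dots,B'_k$ are simply connected of diameter less than $\epsilon_0$, and all but the last have diameter less than $\epsilon_1$, then $\operatorname{diam}B'_k<\epsilon_1$. Lemmas 2.1 and 2.2 then complete the induction.

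So let $V$ be a covering disc and let $S$ be a component of $f^{-k}(V\cap B')$ in $B'_k$. We must show that $\operatorname{diam}S<\epsilon_2$. If $V$ is of the second kind, this follows from Lemma 3.1.

Otherwise let $V_0$ be the concentric disc of radius $K$, and let $V_i$ be the chain with $V_k\supset S$. If $V_k$ meets $T_k$, the induction hypothesis applies. If not, take the first $i$ for which $V_i$ misses $T_i$. Then $\operatorname{diam}V_{i-1}<\epsilon$, so $V_i$ is a small simply connected domain of degree at most $d^{D+1}$ over $V_0$.

We claim that $V_i$ misses $\hat{\mathbb R}$. Fill in the holes of $V_{i-1}\cup B'_{i-1}$. This gives a symmetric simply connected domain with trace in $T_{i-1}$. The component of its preimage containing $V_i\cup B'_i$ is symmetric and simply connected, so its trace is an interval inside $T_i$. The claim follows.

By Lemma 2.1, $f^{k-i}(S)$ has bounded hyperbolic diameter in $V_i\subset Y\setminus X$. So Lemma 3.1 gives $\operatorname{diam}S<\epsilon_2$ if $\epsilon$ was chosen small enough. ∎

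Applying this to the round disc with trace $3T$, and using Lemma 2.1 and Cauchy's estimates, we obtain a Koebe principle.

**Corollary 3.4.** *Let $T$ be a sufficiently short interval in a fixed compact subset of $Y$. Let $T'$ be an interval with $f^k(T')\subset T$, and assume that the real chain from $3T$ along $T'$ has order at most $D$. Then*
$$|Df^k|\le C|T|/|T'|,\qquad |D^2f^k|\le C|T|/|T'|^2$$
*on the $|T'|/C$-neighbourhood of $T'$, where $C=C(D)$.*

From now on until the end of Section 6 we fix $\epsilon>0$. A *bad sequence* consists of connected sets $E_0,\dots,E_n\subset G$ with $f(E_{k+1})=E_k$ and $\operatorname{diam}E_n\ge\epsilon$. The next proposition says that a bad sequence has to stay close to $X$ and pass many critical points.

**Proposition 3.5.** *For all $D$, $K\ge1$ and $\eta>0$ there is $\delta>0$ with the following property. Let $W$ and $T_0$ be as in Proposition 3.3, and let $B_0\subset W$ be a hyperbolic disc of radius $K+1$ centred on $T_0$. Let $(E_k)$ be a bad sequence with $E_0$ in the concentric disc of radius $K$, and let $B_k\supset E_k$ be the corresponding chain.*

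*Then there is a real chain $T_0,\dots,T_m$ of order $D$, with $m\le n$, such that for each $k\le m$:*

1. *$B_k$ has the properties listed in Proposition 3.3, and $\operatorname{diam}B_k<\eta$;*
2. *$B_k$ contains a point of $X$ within hyperbolic distance $\eta$ of $E_k$.*

*Proof.* We may assume $\eta<\epsilon$. For $k=0$ use Lemma 3.2. Suppose the chain has been constructed up to $k$ and has order less than $D$. Then $k<n$. By Proposition 3.3, $B_k$ is as small as we wish. So $B_{k+1}$ is a small simply connected domain of bounded degree, in which $E_{k+1}$ has bounded hyperbolic diameter. As the sequence is bad, Lemma 3.1 shows that $B_{k+1}$ meets $X$. This determines $T_{k+1}$. Now (1) follows from Proposition 3.3 and (2) from Lemma 3.2. ∎

## 4. An estimate for compositions of inverse branches

This section deals with the maps which will arise as limits of rescaled iterates. Fix $\beta>1$, a bounded open interval $N\supset[-\beta,\beta]$, a constant $C$ and a bound for the degrees. Put $\Sigma=\mathbb C\setminus(\mathbb R\setminus N)$ and
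$$\Pi(z,x)=\frac{|\operatorname{Im}z|}{|z-x|^2}.$$

A *branch* is a triple $(F,g,x)$ of the following kind.

- $F:U\to\Sigma$ is a proper holomorphic map of bounded degree on a symmetric simply connected domain $U\subset\mathbb C$. It commutes with conjugation and has only real critical values.
- $g$ is a continuous inverse of $F$ on the union of $N$ with the upper or the lower half-plane.
- $x\in[-\beta,\beta]$ is a point for which $x'=g(x)$ is real.

Branches normalized by $x'=0$ and $\operatorname{dist}(x',\partial U)=1$ form a compact family. Indeed, in the Riemann coordinates of $U$ and $\Sigma$ the map $F$ is a Blaschke product, and the maps $g$ are equicontinuous up to $N$ by Lemma 2.1. Along a convergent sequence, $F$ and $g$ converge locally uniformly.

By the maximum principle $F^{-1}(N)$ contains no closed curve. So if $g(u_1)$ and $g(u_2)$ are real, the arc $g([u_1,u_2])$ is the real segment between them. Thus the real values of $g$ form an interval, possibly a single point. By reflection, its interior contains no critical point of $F$.

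A branch is *admissible* if

- **(M1)** $\operatorname{dist}(x',\partial U)\le C$;
- **(M2)** $F$ has a critical point within hyperbolic distance $C$ of $x'$;
- **(M3)** all real values of $g$ lie in $[-1,1]$.

**Lemma 4.1.** *There is $\theta_0>0$ such that, for every admissible branch, $|z|\le\beta$ and $|g(z)|\ge\beta$ imply $\Pi(g(z),0)\ge\theta_0$.*

*Proof.* Take a sequence of counterexamples with $\Pi(g(z),0)\to0$. By (M1) the points $g(z)$ are bounded. Since $|g(z)-x'|\ge\beta-1$, the numbers $\operatorname{dist}(x',\partial U)$ are bounded below. So we can pass to a limit branch, for which $g(z)$ is real, $|g(z)|\ge\beta$ and $|x'|\le1$. This $g$ is real and regular on some interval which it maps outside $[-1,1]$. The approximating branches then have real values outside $[-1,1]$, contrary to (M3). ∎

**Lemma 4.2.** *There are $\kappa,\gamma,\rho\in(0,1)$ with the following property. Let $(F,g,x)$ be admissible with $|x|\le1$, let $z$ be a non-real point in the domain of $g$ with $|z|\ge\beta$, and put*
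$$a=\Pi(g(z),x')/\Pi(z,x).$$
*Then $a\ge\kappa$, and $F$ is defined and satisfies $|F'|\le e^{-\gamma}a$ on the disc $|w-x'|<\rho/a$.*

*Proof.* Assume that $g$ is defined on the upper half-plane, and suppose first that the branch is normalized. The function
$$h(z)=\Pi(g(z),x')=\pm\operatorname{Im}\frac1{x'-g(z)}$$
is positive and harmonic, and $y\,h(x+iy)\to|F'(x')|$ as $y\downarrow0$. By the Herglotz representation,
$$h_0=h-|F'(x')|\,\Pi(\cdot,x)\ge0 .$$
If $h_0$ vanished somewhere it would vanish identically, and $g$ would be a Möbius map. This is excluded by (M2). By compactness, $h_0(x+i)\ge\kappa_1>0$ uniformly.

Since $|z-x|\ge\beta-1$, Harnack's inequality gives
$$h_0(z)\ge\frac{\operatorname{Im}z}{|z-x+i|^2}\,h_0(x+i)\ge\kappa_2\,\Pi(z,x).$$
So $a\ge|F'(x')|+\kappa_2$. As $F'$ and $F''$ are uniformly bounded on $|w-x'|<1/2$, there are uniform $\gamma,\rho_1>0$ such that $|F'|\le e^{-\gamma}a$ on $|w-x'|<\rho_1$. Take $\rho=\rho_1\kappa_2$.

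Finally, scaling $U$ by a factor $\lambda$ divides both $a$ and $F'$ by $\lambda$. So the second assertion is unaffected, and (M1) gives $a\ge\kappa_2/C$. ∎

**Proposition 4.3.** *There are $\theta>0$ and $n_0\ge2$ with the following property. Let $(F_t,g_t,x_t)$, $0\le t<n$, be admissible branches with $x_{t+1}=g_t(x_t)$. Let $z_{t+1}=g_t(z_t)$, where $|z_t|\ge\beta$ for $1\le t\le n$. Let each index carry one of $b$ labels, and assume that $F_s\circ\dots\circ F_{t-1}$ has no attracting fixed point when $s<t$ have the same label.*

*If $|z_0|\le\beta$, or if $n\ge n_0$ and $\Pi(z_1,0)\ge\theta$, then $\Pi(z_n,0)\ge2\theta$.*

*Proof.* By (M3), for $t\ge1$ we have $|x_t|\le1$ and $z_t\notin\mathbb R$. Put
$$u_t=\log\Pi(z_t,x_t)-\gamma t,\qquad r=\rho e^{-\gamma},\qquad L=\gamma-\log\kappa .$$
By Lemma 4.2, $u_{t+1}\ge u_t-L$, and
$$F_t\big(\mathbb D(x_{t+1},\sigma e^{-u_{t+1}})\big)\subset\mathbb D(x_t,\sigma e^{-u_t})\quad\text{whenever }\sigma e^{-u_t}\le r. \tag{4.1}$$

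Fix an integer $q>b\lceil4/r\rceil$. We claim that $u_n>u_1-q(L+\log4)$. Otherwise, for $1\le i\le q$ let $t_i$ be the first index with $u_{t_i}\le u_1-i(L+\log4)$. Then $u_{t_i}$ is smaller than all earlier values, and $u_{t_{i+1}}<u_{t_i}-\log4$.

Two of these indices, $s<t$, have the same label and satisfy $|x_s-x_t|\le r/2$. Apply (4.1) repeatedly with $\sigma=re^{u_t}$. It shows that $F_s\circ\dots\circ F_{t-1}$ maps $\mathbb D(x_t,r)$ into $\mathbb D(x_s,r/4)$, which is compactly contained in $\mathbb D(x_t,r)$. This yields an attracting fixed point, and the claim is proved.

For $t\ge1$ the numbers $\Pi(z_t,x_t)$ and $\Pi(z_t,0)$ are comparable. Hence
$$\Pi(z_n,0)\ge\kappa_3\,e^{\gamma(n-1)}\,\Pi(z_1,0)$$
with a uniform $\kappa_3>0$. Take $\theta=\kappa_3\theta_0/2$, choose $n_0$ with $\kappa_3e^{\gamma(n_0-1)}\ge2$, and use Lemma 4.1. ∎

## 5. Real bounds

An open interval $I$ is *nice* if no forward iterate of $\partial I$ lies in $I$. The components of the set of points of $I$ which return to $I$ are its *return domains*; they are nice too. The one containing $x$ is denoted $\mathcal L_x(I)$. A real pullback of $I$ by a positive iterate is either disjoint from $I$ or contained in a return domain. The members of a real chain from $I$, from time $1$ up to the first visit to $I$, are pairwise disjoint.

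An interval $R$ is *$\xi$-well inside* $I$ if both components of $I\setminus R$ have length at least $\xi|R|$. We use the following consequence of the two parts of [SV, Theorem A].

**Theorem (van Strien and Vargas).** *Assume that $f|\hat{\mathbb R}$ has a periodic point. There is $\xi>0$ with the following property. Let $I'$ be a short nice interval, and let $x\in I'$ be a recurrent point whose first return to $I'$ does not lie in $\mathcal L_x(I')$. Then every return domain of $I=\mathcal L_x(\mathcal L_x(I'))$ is $\xi$-well inside $I$.*

This does not cover circle homeomorphisms or period doubling. For these two cases we use the classical argument of the shortest interval.

**Proposition 5.1.** *Let $c\in J$ be a recurrent critical point and let $X_0=\omega(c)$. There are $\xi>0$, $D$, and a compact subset of $Y$ containing arbitrarily short intervals of one of the following two types.*

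**Type I.** *A nice interval $I$ which meets the orbit of $c$, and whose return domains are all $\xi$-well inside $I$.*

**Type II.** *An interval $N=\operatorname{int}[Q_{-5},Q_5]$, where $Q_{-5},\dots,Q_5$ are closed intervals with disjoint interiors, lying in this order, and where for some integer $\tau$:*

- *(a) each $Q_i$ has length at least $\xi|N|$ and contains a critical point of $f^\tau$;*
- *(b) a real chain from $N$ of length at most $2\tau$, whose last interval meets $X$, has order less than $D$;*
- *(c) $X\cap N\subset X_0$ and $X\cap f^{-1}(X_0)\subset X_0$, and each orbit in $X_0$ enters $Q_0$ in any $\tau$ consecutive steps;*
- *(d) if $f^k(Q_0)$ meets $[Q_{-3},Q_3]$, then it lies in $[Q_{-4},Q_4]$ and has length at least $\xi|N|$.*

*Proof.* **Case 1: there is no real periodic point.** Then $f|\hat{\mathbb R}$ is monotonically semiconjugate to an irrational rotation [AK]. As there are no wandering intervals, the semiconjugacy is a conjugacy, and $X_0=X=\hat{\mathbb R}\subset Y$.

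Let $\mu$ be the invariant probability measure, let $q_n$ be the closest return times, and put $s=\mu[x,f^{q_n}(x)]$. Any $q_{n+1}$ consecutive points of an orbit are $s$-separated with respect to $\mu$. Any $\tau=2q_{n+1}$ consecutive points meet every closed interval of measure $s$. So a real chain of length at most $10q_{n+1}$, starting from an interval of measure at most $11s$, has order at most $120b$.

Let $Q$ be a shortest closed interval of measure $s$, so that $\mu(3Q)\le3s$. Put $Q_i=f^{-(i+5)q_n}(Q)$. These are adjacent intervals, none shorter than $Q$.

The map $f^{(i+6)q_n}$ sends $Q_{i+1}$ onto $Q$, and sends $Q_i$ onto an interval of length at least $|Q|$. So Corollary 3.4 gives $|Q_{i+1}|\le C|Q_i|$ for $i<5$, and hence $|N|\le C'|Q|$. Properties (a) to (d) follow.

**Case 2: there is a real periodic point.** We first check that preperiodic real points accumulate at $c$ from both sides. The components of the set of non-preperiodic real points are mapped into each other. Suppose the component containing $c$ were non-degenerate. Since it cannot be a wandering interval, either it converges to a periodic orbit, or it falls into a component which some iterate maps into itself without fixed points. In both cases the orbit of $c$ converges to a periodic orbit, which is false.

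Removing the orbits of two nearby preperiodic points, we obtain arbitrarily short nice intervals around $c$ with preperiodic endpoints.

Fix a neighbourhood of $c$ with closure in $Y$. If the theorem above applies to arbitrarily short nice intervals in it, with $x$ in the orbit of $c$, we get type I. So assume it does not. Then for every short nice interval $I$ in this neighbourhood, the orbit of $c$ always returns to the same return domain. Hence it visits $I$ along an arithmetic progression of times, say with difference $p(I)$.

Take $I\ni c$ with preperiodic endpoints, and put $p=p(I)$. The closure of $\{f^{kp+i}(c)\}_{k\geq0}$ has a convex hull $P_i$, $i\bmod p$. These hulls lie in the closures of the disjoint members of a real chain from $I$, so a periodic point in $X_0$ has period at least $p/2$. Since $p\to\infty$ as $|I|\to0$, the set $X_0$ contains no preperiodic point. Therefore the $P_i$ are pairwise disjoint and $X_0\subset Y$.

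By Lemma 2.2 the $P_i$ are short. So we may assume that every critical point in them belongs to $X_0$, and then $f(P_i)=P_{i+1}$.

Suppose that $c'$ is a recurrent critical point and $\omega(c')$ meets $\bigcup P_i$. The endpoints of the $P_i$ have infinite orbits, so $\omega(c')$ meets the interior of some $P_i$. Then the orbit of $c'$ enters the cycle. By recurrence $c'$ lies in the cycle, and so in $X_0$. Thus each $\omega(c')$ either lies in $X_0$ or misses $\bigcup P_i$.

The map $f^p$ has a fixed point $\alpha$ in the interior of $P_0$. Both components of $I\setminus\{\alpha\}$ are nice, and both are visited by $c$. The two progressions of visiting times partition the multiples of $p$, so both have difference $2p$. Repeating the argument gives nested cycles of disjoint intervals, with periods $p_n=2^np$.

Let $P$ be the shortest interval in the cycle of period $p_n$. Then $3P$ contains no other interval of this cycle, and the same is true of its pullbacks along the cycle. If such a pullback contains a given critical point, then its interval of the cycle either contains that point or is the first one on its left or right. So the chain has order at most $3b$ in each period.

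Put $\tau=p_{n+4}$. Let $Q_{-5},\dots,Q_5$ be eleven consecutive intervals among the sixteen of period $\tau$ which lie in $P$. Then (b) and (c) hold.

By Corollary 3.4, $|D^2f^\tau|\le C/|P|$ on $P$. Each $Q_i$ is mapped onto itself by $f^\tau$ and contains a critical point of this map. Hence $|Q_i|\le C|Q_i|^2/|P|$, which gives (a). Finally (d) holds because $f^k(Q_0)$ is an interval of the cycle of period $\tau$. ∎

## 6. Pullbacks of sets which avoid the real line

**Proposition 6.1.** *For each $\epsilon>0$ there is $\delta>0$ such that every pullback of a connected subset of $G$ of diameter less than $\delta$ has diameter less than $\epsilon$.*

Call a point *bad* if bad sequences start in arbitrarily small neighbourhoods of it. By compactness, it suffices to show that there are no bad points. Every bad point has a bad preimage. By Lemma 3.1, every bad point in $Y$ belongs to $X$.

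### Reduction to a recurrent critical point

Suppose that $y$ is bad. If $y$ is parabolic, a bad sequence which starts near $y$ stays near $y$ as long as it follows the local inverse branch. So some other preimage of $y$ is bad. If $y$ is not parabolic, its preimages lie in $Y$. In either case there is a bad point in $Y$, and hence in $X$.

Apply Proposition 3.5 to a small round disc about this point, with $D=b+1$. The resulting real chain consists of short intervals and contains some critical point twice. That critical point is therefore recurrent. Letting the disc shrink and $\eta\to0$, we find a bad recurrent critical point $c$. We shall derive a contradiction from this.

### Windows

Take a sequence of intervals as in Proposition 5.1, all of one type, with lengths tending to $0$. Its index $j$ will mostly be suppressed. For each $j$ we define at most $b$ *windows* $R\subset N$.

In type II there is one window, formed by $R=[Q_{-2},Q_2]$ and $N$.

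In type I, consider the first entry into $I$, at a positive time, of each real critical point. If it lies in a return domain, let $R$ be the closure of that domain, and let $N\subset I$ be the concentric open interval of length $(1+\xi)|R|$. In this type we put $D=b+2$.

In each window use the affine coordinate in which $R=[-1,1]$. After passing to a subsequence, $N$ converges in this coordinate to an interval, which defines the slit plane $\Sigma$ of Section 4. Fix $\beta>1$ such that $[-\beta,\beta]$ stays a definite distance inside $N$, and in type II inside $[Q_{-3},Q_3]$.

Let $W$ be the round disc of radius $|N|^{1/2}$ about the midpoint of $R$, slit along $\hat{\mathbb R}\setminus N$. Let $B_0\subset W$ be the hyperbolic disc of radius $K_j+1$ about this midpoint. We let $K_j\to\infty$ and $\eta_j\to0$ so slowly that Proposition 3.5 applies. In the coordinate of the window, $B_0$ converges to $\Sigma$.

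For $\theta>0$, which will be chosen later, put
$$\Delta=\{|z|\le\beta\}\cup\{|\operatorname{Im}z|\ge\theta|z|^2\}.$$
This is a compact subset of $\Sigma$, and $\Delta\cap\mathbb R=[-\beta,\beta]$.

We say that a bad sequence is *controlled at time $k$* in a window if $E_k\subset\Delta$ in the coordinate of that window. In type I we also require:

$(*)$ There is a path-connected set $Z$ which contains a critical point $c'$, meets $E_{k+i}$, and satisfies $f^i(Z)\subset\{|z|\le\beta\}$. Here $i\ge1$ is the first entry time of $c'$ into $I$.

### One step

**Lemma 6.2.** *There is $C$, independent of $\theta$, such that the following holds for large $j$. Let a bad sequence be controlled at time $0$, and let $B_k\supset E_k$ be the chain starting from the domain $B_0$ of its window.*

*Then there are $k\ge1$, for which Proposition 3.5(1) holds, a window $R'\subset N'$, and a point $y\in R'\cap B_k$ within hyperbolic distance $\eta_j$ of $E_k$, such that:*

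- *(i) $\operatorname{dist}(y,\partial B_k)\le C|R'|$;*
- *(ii) on each side of $y$, the interval $R'$ contains either a point of $\partial B_k$, or a critical point of $f^k$ at distance at least $|R'|/C$ from $y$;*
- *(iii) some connected subset of $B_k$ meets $E_k$, contains a critical point of $f^k$, and is mapped by $f^k$ into the hyperbolic disc of radius $C$ about the centre of $B_0$.*

*In type I, $(*)$ holds at time $k$ for the new window.*

*Proof.* Let $T_0,\dots,T_m$ be the chain of Proposition 3.5.

**Type I.** Let $I_l\supset T_l$ be the real chain from $I$, and call $l\ge1$ a *visit* if $I_l\subset I$. Up to the first visit this chain has order at most $b$. Its total order is at least $b+2$, so there is a time $k^*\le m$ after the first visit at which it contains a critical point. Take the first such $k^*$, and let $k$ be the last visit before $k^*$.

The return domain containing $I_k$ contains the first entry of this critical point into $I$. So its closure is the interval $R'$ of a window. The trace of $B_k$ lies in $R'$, so the point $y$ given by Proposition 3.5(2) satisfies (i) and (ii).

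Join $E_{k^*}$ to the trace of $B_{k^*}$ by an arc $\sigma$ of hyperbolic length at most $\eta_j$. By the Schwarz lemma and Koebe's theorem, $f^{k^*-k}(\sigma)$ lies within $O(\eta_j|R'|)$ of $R'$. So $Z=I_{k^*}\cup\sigma$ satisfies $(*)$ at time $k$.

For (iii), take $Z$, $c'$ and $i$ from $(*)$ at time $0$. For $0<l<i$ the domain $B_l$ contains $f^{i-l}(c')\notin I$, so $l$ is not a visit. Thus $k\ge i$. Now lift a path in $Z$ from $E_i$ to $c'$ by $f^{k-i}$, starting at a point of $E_k$.

**Type II.** By (b) we have $m>2\tau$. Take $x\in X\cap B_{2\tau}$ within hyperbolic distance $\eta_j$ of $E_{2\tau}$. By (c) there is $k\in[\tau,2\tau]$ with $y=f^{2\tau-k}(x)\in Q_0$. By the Schwarz lemma, $y$ is within $\eta_j$ of $E_k$.

The real point $f^k(y)$ is within $\eta_j$ of $\Delta$, so it lies in $[Q_{-3},Q_3]$. By (d), $f^k(Q_0)$ lies in $[Q_{-4},Q_4]$, so $Q_0\subset B_k$. The union of $Q_0$ with a short arc from $y$ to $E_k$ gives (iii). The critical points in $Q_{\pm2}$ give (ii).

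Finally, by (d) the hyperbolic diameter of $f^k(Q_0)$ in $B_0$ is bounded below. Hence so is that of $Q_0$ in $B_k$, which gives (i). ∎

We also need a starting point: *for large $j$ there is a bad sequence which is controlled at time $0$ and has $E_0\subset\{|z|\le\beta\}$.*

In type II, take a backward orbit of $c$ consisting of bad points. It lies in $X$, so by (c) it contains a point of $Q_0$, and we start there.

In type I, let $I_0$ be the component containing $c$ of the set of points whose orbits meet $I$. Take a very small round disc $W$ about $c$ with trace in $I_0$. Take a bad sequence for which $E_0$ has hyperbolic diameter less than $1/j$ in the corresponding $B_0$. Apply the stopping rule of the type I proof to the real chain from $I_0$. At the resulting time $k$, condition $(*)$ holds, and $E_k$ lies within $o(|R'|)$ of $R'$ by Lemma 2.1 and (i). Discard the earlier terms.

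### Limits of steps

Consider one step as in Lemma 6.2 for each $j$, written in the coordinates of its two windows. Pass to a subsequence along which $E_0$, $E_k$ and $y$ converge. This is possible because $E_k$ has bounded hyperbolic diameter in $B_k$, so that it is bounded by (i).

If $\operatorname{dist}(y,\partial B_k)\to0$, then $E_k$ shrinks to a point of $[-1,1]$. We call such a step *degenerate*.

Otherwise, along a further subsequence, $f^k:B_k\to B_0$ converges to a map $F:U\to\Sigma$ as in Section 4. Since $E_0$ avoids the real line, it lies in one half of $B_0$. An inverse branch of $f^k$ on this half maps $E_0$ onto $E_k$. These inverse branches converge to an inverse $g$ of $F$, and $\lim E_k=g(\lim E_0)$ contains $\lim y$.

Let $x\in[-\beta,\beta]$ be any point with $g(x)$ real. Then $(F,g,x)$ is admissible, with a constant independent of $\theta$. Indeed, $F(\lim y)\in[-\beta,\beta]$, so (i) and Lemma 2.1 give (M1). Similarly (iii) and Lemma 2.1 give (M2). The real values of $g$ form an interval in $U$ which contains $\lim y$ and has no critical point in its interior. So (ii) gives (M3).

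With these constants we now fix $\theta$ and $n_0$ as in Proposition 4.3.

### Conclusion of the proof of Proposition 6.1

For each large $j$, take the bad sequence found above and apply Lemma 6.2 repeatedly, as long as the sequence is controlled. Denote the sets at the successive stopping times by $E^0,E^1,\dots$. The sequence is finite, so there is a first $n\ge1$ with $E^n\not\subset\Delta$. Choose $z_n\in E^n\setminus\Delta$, and let $z_t\in E^t$ be its images.

If $n>n_0$, keep only the last $n_0$ steps and renumber. Label each index by its window. Pass to a subsequence of $j$ along which $n$ and the labels are constant, and the points $z_t$ and all the steps converge. We keep the same notation for the limits. Then $|z_n|\ge\beta$ and $\Pi(z_n,0)\le\theta$.

If $|z_t|\le\beta$ for some $t<n$, discard the steps before the last such $t$ and renumber. Now $|z_t|>\beta$ for $0<t<n$, so no remaining step is degenerate. Moreover, either $|z_0|\le\beta$, or $n=n_0$ and $\Pi(z_1,0)\ge\theta$.

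Let $x_n$ be the limit of the points $y$ of the last step, and put $x_t=F_t(x_{t+1})$. Then $x_t$ is a real point of the limit of $E^t$. So $|x_t|\le\beta$ and $g_t(x_t)=x_{t+1}$, and the branches $(F_t,g_t,x_t)$ are admissible.

An attracting fixed point of a composition between equal labels would persist for large $j$. It would give attracting periodic points of $f$ arbitrarily close to $X\subset J$, which is impossible. So Proposition 4.3 applies and gives $\Pi(z_n,0)\ge2\theta$. This is a contradiction. ∎

## 7. The proof of Theorem A

We first show that the pullbacks in Proposition 6.1 actually shrink.

**Lemma 7.1.** *There are $\delta_0>0$ and a non-increasing sequence $\lambda_n\to0$ such that every pullback by $f^n$ of a connected subset of $G$ of diameter less than $\delta_0$ has diameter at most $\lambda_n$.*

*Proof.* Cover the sphere by finitely many small round discs, and let $\delta_0$ be a Lebesgue number of this cover. The intersections of these discs with $G$ have finitely many components $H$. Each $H$ is simply connected, because no component of $\bar A\cup\hat{\mathbb R}$ fits inside one of the discs.

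By Proposition 6.1, all pullbacks $H_n$ of $H$ have diameter less than $\epsilon_1$. They avoid $X$, so they are simply connected and have degree at most $d^b$ over $H$.

Given $\epsilon$, write $H$ as a finite union of path-connected sets so small that their pullbacks have diameter less than $\epsilon$. Let $\Theta\subset H$ be a continuum meeting all of them. Every point of $H_n$ is within $\epsilon$ of $f^{-n}(\Theta)\cap H_n$. This set has at most $d^b$ components, and by Lemmas 2.1 and 2.2 their diameters tend to $0$ uniformly. Hence $\operatorname{diam}H_n\le3d^b\epsilon$ for large $n$. ∎

*Proof of Theorem A.* We have $y\in Y$. For non-real $y$ the assertion is Proposition 6.1. So let $B_0$ be a small round disc about a real point $y$, let $B_k$ be a chain, and put $s_k=\operatorname{diam}B_k$.

Choose an increasing function $\varphi(s)\ge s$, tending to $0$ with $s$, which bounds two quantities:

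- the diameter of each component of the preimage of a set of diameter at most $s$;
- twice the diameter of each pullback of a connected subset of $G$ of diameter at most $s$.

As long as the chain is small and meets $\hat{\mathbb R}$, it consists of symmetric simply connected domains, and their critical points lie in their traces. If $B_{i+1},\dots,B_k$ contain no critical point, the halves of $B_k$ are pullbacks of the halves of $B_i$. So $s_k\le\varphi(s_i)$, and also $s_k\le2\lambda_{k-i}$ if $s_i<\delta_0$.

Choose $s$ with $\varphi^{2b+3}(s)<\min(\epsilon,\epsilon_1,\delta_0)$, and then $L$ with $2\lambda_L<s$. No critical point in $Y$ is periodic. So by Lemma 2.2 we can take $B_0$, of diameter less than $s$, so small that no real chain from its trace contains the same critical point twice within $(b+1)(L+1)$ steps.

Then at most $b$ critical steps occur between successive runs of $L$ non-critical steps, and each such run brings the diameter below $s$. By induction, $s_k\le\varphi^{2b+1}(s)$ while the chain meets $\hat{\mathbb R}$. Once it leaves $\hat{\mathbb R}$ it lies in $G$, and from then on $s_k\le\varphi^{2b+3}(s)$. ∎

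## 8. The proof of the Main Theorem

Assume that $J$ is connected, so that all Fatou components are simply connected. We may assume $J\ne\hat{\mathbb C}$. By Whyburn's criteria [Wh, Chapter VI, §4], used for rational maps in [TY], it suffices to prove two statements for each $\epsilon>0$.

1. Each Fatou component is a finite union of connected sets of diameter less than $\epsilon$. This implies that its boundary is locally connected.
2. Only finitely many Fatou components have diameter greater than $\epsilon$.

Put $A_n=f^{-n}(A)$, and write $A_2\cap G$ as a finite union of path-connected sets $S_i$ of diameter less than $\delta_0$.

Let $U$ be a fixed Fatou component. Either $U$ avoids $\hat{\mathbb R}$, or it is symmetric and $\hat{\mathbb R}$ cuts it into two halves. So each component of $U\setminus\hat{\mathbb R}$ meets $A$. Since $\bar A\cap U\subset A_1$, each $S_i\subset U$ can be joined to $A_1$ by a path in $U\cap G$.

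Hence there is $M$ such that every point of $(A_2\setminus A_1)\cap G$ in a fixed component is joined to $A_1$ by a path in $G$, inside that component, which consists of at most $M$ arcs of diameter less than $\delta_0$. We call these *model paths*.

A *path of level $n$* is a concatenation $\gamma_k\gamma_{k-1}\cdots\gamma_n$, where each $f^l\circ\gamma_l$ is a model path. It lies in $f^{-n}(G)$, and for $i\le n$ its image under $f^i$ is a path of level $n-i$. By Lemma 7.1, $\operatorname{diam}\gamma_l\le M\lambda_l$.

Choose $L\ge1$ with $\lambda_L<\delta_0/2$, and then $n_1$ with $LM\lambda_{n_1}<\delta_0/2$. We claim that every path of level $n_1$ has diameter less than $\delta_0$. Its last $L$ pieces have total diameter less than $\delta_0/2$. The rest is mapped by $f^L$ to a path of level $n_1$ with fewer pieces. By induction on the number of pieces and Lemma 7.1, the rest has diameter at most $\lambda_L$. This proves the claim.

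It follows that every path of level $n\ge n_1$ has diameter at most $\lambda_{n-n_1}$.

Now let $U$ be any Fatou component, let $m$ be the least integer for which $f^m(U)$ is fixed, and let $n\ge\max(m,n_1)$. Take $z\in U\setminus A_{n+1}$ whose orbit avoids $\hat{\mathbb R}$. Then $z\in A_{k+2}\setminus A_{k+1}$ for some $k\ge n$. Lifting a model path by $f^k$ joins $z$ to a point $z'\in A_{k+1}\setminus A_k$ with $f^k(z')\in G$. We can repeat this until we reach $A_{n+1}$. Thus

$$\text{a dense set of points of }U\text{ is joined in }U\text{ to }A_{n+1}\text{ by paths of diameter}\le\lambda_{n-n_1}. \tag{8.1}$$

The set $A_{n+1}\cap U$ is semialgebraic, so it is a finite union of small connected sets. Attach to these the paths of (8.1) and take closures in $U$. For large $n$ this proves (1).

For (2), let $m>n_1$ and take $n=m$. The map $f^{m-1}$ has degree at most $d^b$ on $U$, because the components along the way are distinct. It sends $A_{m+1}\cap U$ into $A_2\setminus\bar A$. So a dense subset of $A_{m+1}\cap U$ is covered by a bounded number of pullbacks of the $S_i$, each of diameter at most $\lambda_{m-1}$. As $U$ is connected, (8.1) gives
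$$\operatorname{diam}U\le C(\lambda_{m-1}+\lambda_{m-n_1}),$$
with $C$ independent of $U$. Only finitely many components have a given $m$, so (2) follows. This proves the Main Theorem. ∎

**Remark 8.1.** If $J$ contains no recurrent critical point, no symmetry is needed. Replace $\hat{\mathbb R}$ by the empty set. Lemma 3.1 then shows that there are no bad points, and Lemma 7.1 and this section are unchanged.

*Proof of Corollary B.* By [QY], a component of the filled Julia set is a point unless it is eventually mapped to a periodic component containing a critical point. Let $K$ be such a periodic component. An iterate of $f$ has a polynomial-like restriction with filled Julia set $K$. Let $P$ be its straightening [DH].

The recurrent critical points of $P$ in its Julia set correspond to points of $X\cap K$. If $K$ meets $\mathbb R$, then $K$ is symmetric and the straightening can be done symmetrically, so the Main Theorem applies to $P$. Otherwise Remark 8.1 applies. In both cases $\partial K$ is locally connected, and therefore so are the components of its preimages. ∎
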